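# Polynomial phase ordering for Ising–Gibbs samplers on the two-dimensional torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the global spin flip is the only obstruction to rapid mixing of the Gibbs sampler for the Ising model on the $L\times L$ torus. For every
$$\beta>\beta_c=\tfrac12\log(1+\sqrt2),$$
the sampler started from any flip-invariant distribution mixes in time polynomial in $L$. This covers independent uniform spins, that is, a quench from infinite temperature. From an arbitrary configuration, the sampler comes close to a mixture of the two pure phases in polynomial time. The exponent does not depend on $\beta$. To our knowledge, no subexponential bound from the uniform start was known at any fixed low temperature.

## 1. Introduction

Below the critical temperature, the Gibbs sampler for the two-dimensional Ising model needs exponential time to pass from one phase to the other [18]. Its worst-case mixing time therefore says little about the basic experiment of phase ordering [3], in which one starts from independent uniform spins and waits for a phase to form. This start is symmetric, so the sampler never needs to cross between the phases. It should then mix in polynomial time, unless the state space contains some other trap.

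Marcelli and Martinelli [17] studied this question for a box with free boundary at very low temperature. They showed that relaxation to one of the phases is much faster than full relaxation. Polynomial bounds modulo the spin flip are known on the complete graph [14, 5].

On sparse graphs, rapid convergence has been proved when the initial state already favours a phase. Gheissari and Sinclair [8] treat a random ground state on the torus. Gheissari and Sly [9] treat strongly biased product measures on $\mathbb Z^2$, and [10, 20] treat biased states on random regular graphs. A phase can also be selected by plus boundary conditions. In that setting the quasi-polynomial bound of Lubetzky, Martinelli, Sly and Toninelli [16] was recently improved to a polynomial one by Ganguly and Gheissari [7].

In this paper nothing selects a phase. Our contributions are the following.

- We prove polynomial mixing from every symmetric start, throughout the low-temperature regime.
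- We prove that any measure on the torus which satisfies the Gibbs equations up to a polynomially small error is close to a mixture of the two phases.

Two features of the problem put it outside the earlier methods.

- Monotonicity traps the sampler between the all-plus and all-minus chains, which stay apart for exponential time. The censoring inequality of Peres and Winkler [21] does not apply to a disordered start.
- The sampler can form stripes that wind around the torus. Curvature does not shrink a stripe. It disappears only when its two sides wander into each other.

Our starting point is the idea of Mossel and Sly [19]. For each vertex they run a different censored dynamics, which is not meant to reach the global equilibrium, and they use it only to bound the true chain at that vertex. We use one censored dynamics for each possible defect of the configuration. The censored region is chosen from the configuration itself, so that frozen spins supply the boundary condition which the torus lacks.

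In place of the censoring inequality we use the fact that, at some polynomial time, the law of the sampler is almost invariant under every single-site update. This use of entropy goes back to Holley [12], and was made quantitative for other problems in [15, 2].

### 1.1. Our results

Let $\pi$ be the Ising measure on $\mathbb T=(\mathbb Z/L\mathbb Z)^2$, and let $P_t$ be the semigroup of the continuous-time Gibbs sampler.

**Theorem 1.** *For every $\beta>\beta_c$ there is $L_0(\beta)$ such that the following holds for $L\ge L_0$. If $\nu$ is invariant under $\sigma\mapsto-\sigma$, then*
$$\|\nu P_t-\pi\|\le \exp\bigl(-\lfloor t/L^{74}\rfloor\bigr)\qquad\text{for all } t\ge0.$$
*The spectral gap on functions with $f(\sigma)=f(-\sigma)$ is at least $L^{-74}$.*

For starts without symmetry we have the following result. The phases $\pi^\pm$ are defined in Section 1.2.3.

**Theorem 2.** *For every $\beta>\beta_c$ there is $C(\beta)$ such that, for every configuration $x$ and every $t\ge L^{74}$, some $a\in[0,1]$ satisfies*
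$$\|P_t(x,\cdot)-a\pi^+-(1-a)\pi^-\|\le C/L.$$

We have not tried to optimize the exponent. We expect the true worst-case time in Theorem 1 to be of order $L^3$.

### 1.2. Standard background

Throughout, $L$ is large and $C,c>0$ depend only on $\beta$. We write $\varepsilon_L$ for any quantity, depending only on $\beta$ and $L$, that decays faster than every power of $L$. The norm $\|\cdot\|$ is total variation, that is, half the $\ell^1$ norm.

#### 1.2.1. The Ising model

The Ising measure gives $\sigma\in\{\pm1\}^{\mathbb T}$ probability proportional to $\exp(\beta\sum_{uv}\sigma_u\sigma_v)$, the sum being over nearest-neighbour pairs. We also use the model on finite subsets of $\mathbb Z^2$ and of cylinders, with the outside spins fixed. These measures satisfy the FKG inequality and are increasing in the boundary condition.

We write $\partial S$ for the set of sites outside $S$ with a nearest neighbour in $S$. The configuration $\sigma^v$ is $\sigma$ with the spin at $v$ flipped.

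#### 1.2.2. Gibbs sampling

Let $E_v$ be the kernel that resamples $\sigma_v$ from its conditional law. The Gibbs sampler has generator $\sum_v(E_v-I)$. Its mixing time $\tau_{\rm mix}$ is the first time at which the worst-case distance to stationarity is at most $1/2e$. At time $t$ this distance is at most $\exp(-\lfloor t/\tau_{\rm mix}\rfloor)$.

#### 1.2.3. Contours

Triangulate the lattice by adding the diagonal of direction $(1,-1)$ to every face. The words *adjacent*, *path*, *circuit* and *cluster* refer to this triangulation. The interaction remains nearest-neighbour.

The *contours* of $\sigma$ are the curves of the dual hexagonal lattice that cross exactly the edges whose ends have opposite spins. They are disjoint simple closed curves. They agree with the usual Peierls contours under one of the two standard splitting rules.

The ends of the edges crossed by a contour form its two *flanks*, one plus and one minus. Each flank is traced by a path that follows the contour. Diameters are $\ell^\infty$ diameters of lifts to the plane.

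If all contours are contractible, the sites enclosed by none of them form a single cluster. Let $\Omega^+$ (resp. $\Omega^-$) be the event that all contours are contractible and this cluster is plus (resp. minus). The phases are $\pi^\pm=\pi(\cdot\mid\Omega^\pm)$.

### 1.3. A general theorem

For a finite measure $\nu$ on configurations, define its *defect* by
$$\Phi_v(\nu)=\|\nu E_v-\nu\|,\qquad \Phi(\nu)=\sum_{v\in\mathbb T}\Phi_v(\nu).$$
Theorems 1 and 2 both follow from the next statement, which makes no reference to time.

**Theorem 3.** *Let $\beta>\beta_c$. For every probability measure $\nu$ on $\{\pm1\}^{\mathbb T}$, with $a=\nu(\Omega^+)$,*
$$\|\nu-a\pi^+-(1-a)\pi^-\|\le CL^{34}\,\Phi(\nu)+\varepsilon_L.$$

This is a stability version, on the torus, of the theorem of Aizenman [1] and Higuchi [11]. A finite-volume version for exact Gibbs measures was proved by Coquille and Velenik [4].

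### 1.4. Proof sketch

A measure of small defect is barely changed by a polynomially long run of any censored dynamics. Such a measure therefore gives little mass to any feature that some censored dynamics destroys.

#### 1.4.1. Local mixing

Suppose that in every column the minus boundary spins lie below the domain and the plus boundary spins lie above it. We show that the sampler then mixes in polynomial time, at any temperature. The proof releases the sites one at a time and controls each release by an exact summation by parts.

#### 1.4.2. Droplets

Every large contractible contour has an arc that bulges away from a straight line and fits in a window smaller than the torus. We freeze a path outside the bulge and let the inside relax. This flattens the bulge.

#### 1.4.3. Stripes

Freezing one non-contractible contour turns the torus into a cylinder with plus on top and minus at the bottom. With polynomial probability the plus cluster of the top reaches the bottom. One more spin flip then cuts the stripe into a large droplet, which has already been excluded.

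## 2. Proofs

In this section we prove the three theorems, assuming two lemmas on contours that are proved in Sections 4 and 5.

### 2.1. Monotone coupling

We run all dynamics with the same Poisson clocks and the same uniform variables. Suppose $X$ and $Z$ are both updated on a set $D$. If $X\ge Z$ on $D$ initially and on $\partial D$ at all times, then $X\ge Z$ on $D$ at all times. This remains true if $Z$ is held at $-1$, or $X$ at $+1$, on part of $D$. Whenever $X\ge Z$,
$$\mathbb P(X\ne Z)\le\tfrac12\sum_v\mathbb E\,[X(v)-Z(v)].\tag{1}$$

### 2.2. Censoring

A *censoring rule* is a map $\sigma\mapsto\mathcal D(\sigma)\subseteq\mathbb T$ such that $\mathcal D(\sigma^v)=\mathcal D(\sigma)$ whenever $v\in\mathcal D(\sigma)$. Let $P_t^{\mathcal D}$ be the dynamics that updates only the sites of $\mathcal D(\sigma)$. This set stays the same along a trajectory.

**Lemma 1.** *For every censoring rule, every finite measure $\nu$ and every $T\ge0$,*
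$$\|\nu P_T^{\mathcal D}-\nu\|\le T\,\Phi(\nu).$$

*Proof.* The generator is $\mathcal G=\sum_v\mathbf 1_{\{v\in\mathcal D\}}(E_v-I)$. The event $\{v\in\mathcal D\}$ is invariant under flipping $v$, so
$$\nu\mathcal G=\sum_v\mathbf 1_{\{v\in\mathcal D\}}(\nu E_v-\nu).$$
This has norm at most $\Phi(\nu)$. Now use $\nu P^{\mathcal D}_T-\nu=\int_0^T\nu\mathcal GP^{\mathcal D}_s\,ds$ and the fact that Markov kernels do not increase the norm. ∎

Our main example is the following. Given disjoint sets $W$ and $F$, call $S\subseteq W$ *admissible* if $\sigma=+$ on $\partial S\setminus F$. A union of admissible sets is admissible, so there is a largest one, $\mathcal D_{W,F}(\sigma)$.

This is a censoring rule. Indeed, if $v\in\mathcal D_{W,F}(\sigma)$, then $\mathcal D_{W,F}(\sigma)$ is admissible for $\sigma^v$. Hence $\mathcal D_{W,F}(\sigma^v)\supseteq\mathcal D_{W,F}(\sigma)\ni v$, and exchanging $\sigma$ and $\sigma^v$ gives equality.

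An update flips the spin with probability at least $c$. So for every event $A$ we have $\nu E_v(A)\ge c\,\nu(\sigma^v\in A)$, and therefore
$$\nu(\sigma^v\in A)\le C\bigl(\nu(A)+\Phi_v(\nu)\bigr).\tag{2}$$

### 2.3. Proof of Theorem 3

Set $K=\lceil\log^2L\rceil$. Let $\mathcal L$ be the event that some contractible contour has diameter at least $K$. Let $\mathcal N$ be the event that some contour is not contractible. The next two lemmas hold for every probability measure $\nu$.

**Lemma 2 (Droplets).** $\nu(\mathcal L)\le CL^{16}\Phi(\nu)+\varepsilon_L$.

**Lemma 3 (Stripes).** $\nu(\mathcal N)\le CL^{29}\Phi(\nu)+\varepsilon_L$.

We also use the following result of [16, Theorem 1 and Corollary 2]. For $\beta>\beta_c$, the sampler on a square of side $m=2^j-1$ with plus boundary has
$$\tau_{\rm mix}\le m^{C\log m}.\tag{3}$$

Let $\nu_\pm$ be the restriction of $\nu$ to $\Omega^\pm\setminus\mathcal L$, and let $a_\pm$ be its mass. The rest of $\nu$ is carried by $\mathcal X=\mathcal L\cup\mathcal N$.

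We first bound the defect of $\nu_+$. The quantity $\Phi_v$ is the sum, over pairs $\{\sigma,\sigma^v\}$, of the absolute net flow between them. Restriction can increase this flow only when exactly one member of the pair, say $\sigma$, lies in $\Omega^+\setminus\mathcal L$, and the new flow is then at most $\nu(\sigma)$.

In that case the minus clusters of $\sigma$ have diameter less than $K$, so those of $\sigma^v$ have diameter at most $2K+2$. Hence $\sigma^v\notin\Omega^-$, and so $\sigma^v\in\mathcal X$. By (2) and Lemmas 2 and 3,
$$\Phi(\nu_+)\le\Phi(\nu)+\sum_v\nu(\sigma^v\in\mathcal X)\le CL^{31}\Phi(\nu)+\varepsilon_L.\tag{4}$$

Let $\rho$ be the law at time $L$ of the sampler started from all plus. As in [19], we compare $\nu_+$ with $\rho$ one vertex at a time.

Fix $v$, and let $B$ be a square centred at $v$ with side $2^j-1\in[4K,8K+1]$. Let $m_B$ be the mean of $\sigma_v$ in $B$ with plus boundary. By (3), the sampler in $B$ with plus boundary is within $\varepsilon_L$ of equilibrium at time $L$. Holding the spins outside $B$ at plus gives
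$$\rho(\sigma_v)\le m_B+\varepsilon_L.\tag{5}$$

For the opposite bound use the rule $\mathcal D=\mathcal D_{B,\emptyset}$. On $\Omega^+\setminus\mathcal L$, the vertex $v$ together with the minus clusters adjacent to it is an admissible set, so $v\in\mathcal D$. On $\mathcal D$, the censored dynamics dominates the sampler in $B$ with plus boundary started from all minus. Thus $\nu_+P_L^{\mathcal D}(\sigma_v)\ge a_+m_B-\varepsilon_L$. Applying Lemma 1 to $\mathcal D$ and to the uncensored dynamics, we get
$$\nu_+P_L(\sigma_v)\ge a_+m_B-\varepsilon_L-4L\,\Phi(\nu_+).\tag{6}$$

The chain started from all plus dominates every other chain. Summing (5) and (6) over $v$ in (1), and using Lemma 1 once more, gives
$$\|\nu_+-a_+\rho\|\le 3L^3\,\Phi(\nu_+)+\varepsilon_L\le CL^{34}\Phi(\nu)+\varepsilon_L.\tag{7}$$

Now take $\nu=\pi$, whose defect is zero. Lemmas 2 and 3 give $\pi(\mathcal X)\le\varepsilon_L$, and (7) gives $\|\pi^+-\rho\|\le\varepsilon_L$. So we may replace $\rho$ by $\pi^+$ in (7). The same argument applies to $\nu_-$. Finally, $a_+$ and $a_-$ are within $\nu(\mathcal X)$ of $a$ and $1-a$, which proves the theorem. ∎

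Since $\Phi$ is $2L^2$-Lipschitz in total variation, (4) with $\nu=\pi$ also yields
$$\Phi(\pi^\pm)\le\varepsilon_L,\qquad \|\pi-\tfrac12(\pi^++\pi^-)\|\le\varepsilon_L.\tag{8}$$

### 2.4. Proofs of Theorems 1 and 2

Let $\nu$ be any initial law, put $\nu_t=\nu P_t$, and let $H$ denote relative entropy. By Jensen's inequality, Pinsker's inequality and Cauchy–Schwarz,
$$-\frac{d}{dt}H(\nu_t\mid\pi)\ge\sum_vH(\nu_t\mid\nu_tE_v)\ge2\sum_v\Phi_v(\nu_t)^2\ge\frac{2\,\Phi(\nu_t)^2}{L^2}.$$
We have $H(\nu\mid\pi)\le CL^2$. Hence some $s\le L^{74}$ satisfies $\Phi(\nu_s)\le CL^{-35}$. By Theorem 3, $\nu_s$ is within $C/L$ of a mixture of $\pi^+$ and $\pi^-$.

If $\nu$ is flip-invariant then so is $\nu_s$. Averaging the mixture with its flip and using (8) gives $\|\nu_s-\pi\|\le C/L$. The distance to $\pi$ does not increase with time.

The sampler projects to a reversible chain on the pairs $\{\sigma,-\sigma\}$, and this projection preserves distances between flip-invariant measures. We have just shown that the projected chain has $\tau_{\rm mix}\le L^{74}$ for large $L$. Both assertions of Theorem 1 follow.

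For Theorem 2, Lemma 1 and (8) show that $\|\pi^\pm P_r-\pi^\pm\|\le\varepsilon_L$ for $r\le L^{74}$. So from every initial law, the law at time $L^{74}$ is within $C/L$ of a mixture. For $t>L^{74}$, apply this to the initial law $P_{t-L^{74}}(x,\cdot)$. ∎

## 3. Local mixing

In this section the lattice is $\mathbb Z^2$ or a cylinder $\mathbb Z^2/w\mathbb Z$, where $w=(w_1,w_2)$ and $w_1\ge3$. In both cases every column is a copy of $\mathbb Z$.

Let $D$ be a finite set and let $\xi$ be a configuration on its complement. We call $\xi$ *ordered* if, going up any column, one meets first the minus spins of $\xi$, then the sites of $D$, and then the plus spins of $\xi$. Any of the three groups may be empty.

**Lemma 4.** *For every $\beta>0$, the Gibbs sampler on a set of $n$ sites with an ordered boundary condition has $\tau_{\rm mix}\le Cn^6$.*

Dobrushin boundary conditions are also treated in [7]. We need cylinders and rough walls, and we give an independent proof. The identity in Section 3.1 is a rearrangement of the one behind Künsch's non-reversible dynamics for the planar Ising model [13].

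### 3.1. A summation by parts

Let $\mu$ be the Ising measure on $D$ with ordered boundary condition $\xi$. Let $\mathcal E$ be its Dirichlet form, and put $M=\sum_{v\in D}\sigma_v$ and $\theta=\tanh2\beta$. We claim that if $f$ is increasing and $u$ is the lowest site of $D$ in its column, then
$$(1-\theta)\operatorname{Cov}_\mu(f,\sigma_u)\le2\,\mathcal E(f,M).\tag{9}$$

Extend $\sigma$ by $\xi$. For a site $v$ with neighbours $N,S,E,W$ in the four compass directions, set
$$Y_v=(\sigma_N-\sigma_S)\Bigl(\sigma_v-\tfrac\theta2(\sigma_E+\sigma_W)\Bigr).$$
If $v\in D$ and $\sigma_N\ne\sigma_S$, then $E_v\sigma_v=\tanh(\beta(\sigma_E+\sigma_W))=\frac\theta2(\sigma_E+\sigma_W)$. Thus $Y_v=(\sigma_N-\sigma_S)(\sigma_v-E_v\sigma_v)$ for $v\in D$, and in particular $\mu(Y_v)=0$.

Let $\operatorname{Cov}_v$ denote covariance given the spins off $v$. Since $\operatorname{Cov}_v(f,\sigma_v)\ge0$,
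$$\operatorname{Cov}_\mu\Bigl(f,\sum_{v\in D}Y_v\Bigr)=\sum_{v\in D}\mu\bigl[(\sigma_N-\sigma_S)\operatorname{Cov}_v(f,\sigma_v)\bigr]\le2\,\mathcal E(f,M).\tag{10}$$

Let $J$ be the union of the columns that meet $D$ and their neighbouring columns. Only finitely many $Y_v$ with $v\in J$ are nonzero, and their sum does not depend on $\sigma$. To see this, let $(p_y)$ and $(q_y)$ be the spins in two neighbouring columns. Each of the sums
$$\sum_y(p_{y+1}-p_{y-1})p_y,\qquad \sum_y\bigl[(p_{y+1}-p_{y-1})q_y+(q_{y+1}-q_{y-1})p_y\bigr]$$
telescopes. The remaining terms, which involve a column outside $J$, contain only fixed spins. Therefore $\sum_{v\in D}Y_v$ equals a constant plus
$$B=-\sum_{v\in J\setminus D}Y_v.$$

Let $v\notin D$. Because $\xi$ is ordered, $\xi_v=+$ forces $\sigma_N=+$, and $\xi_v=-$ forces $\sigma_S=-$. Hence
$$-Y_v=\begin{cases}-(1-\sigma_S)\bigl(1-\frac\theta2(\sigma_E+\sigma_W)\bigr)&\text{if }\xi_v=+,\\[2pt] (1+\sigma_N)\bigl(1+\frac\theta2(\sigma_E+\sigma_W)\bigr)&\text{if }\xi_v=-.\end{cases}$$
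Both expressions are increasing in $\sigma$. For the site $v$ just below $u$, the second remains increasing after we subtract $(1-\theta)\sigma_u$. So $B-(1-\theta)\sigma_u$ is increasing, and (9) follows from (10) and the FKG inequality.

### 3.2. Proof of Lemma 4

Here $P_s$ is the semigroup on $D$. Apply (9) to the increasing function $f=P_s\sigma_u$ and integrate in $s$:
$$(1-\theta)\int_0^T\operatorname{Var}_\mu(P_{s/2}\sigma_u)\,ds\le2\bigl[\operatorname{Cov}_\mu(\sigma_u,M)-\operatorname{Cov}_\mu(P_T\sigma_u,M)\bigr]\le2n.$$
The last step uses FKG. The integrand is nonincreasing, so $\operatorname{Var}_\mu(P_T\sigma_u)\le Cn/T$.

The density of $\mu(\cdot\mid\sigma_u=-)$ with respect to $\mu$ is $(1-\sigma_u)/(2\mu(\sigma_u=-))$, and $\mu(\sigma_u=-)\ge c$. By reversibility and Cauchy–Schwarz,
$$\|\mu(\cdot\mid\sigma_u=-)P_T-\mu\|\le C\sqrt{n/T}.\tag{11}$$

List the sites of $D$ as $u_1,\dots,u_n$, going downward within each column. Let $\mu_k$ be the Ising measure on $D_k=\{u_1,\dots,u_k\}$, with $\xi$ outside $D$ and minus on $D\setminus D_k$. This boundary condition is ordered, $u_k$ is the lowest site of $D_k$ in its column, and $\mu_{k-1}=\mu_k(\cdot\mid\sigma_{u_k}=-)$.

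Start from all minus, and during the $k$th time interval of length $T$ update only $D_k$. Applying (11) to each $\mu_k$ shows that the law at time $nT$ is within $Cn\sqrt{n/T}$ of $\mu$. The uncensored chain $X^-$ started from all minus dominates this censored one. So for every $v$,
$$\mathbb E X^-_{nT}(v)\ge\mu(\sigma_v)-Cn\sqrt{n/T}.$$

Reflecting vertically and flipping all spins gives the matching upper bound for the chain $X^+$ started from all plus. By (1), the two chains differ at time $nT$ with probability at most $Cn^2\sqrt{n/T}$. This is at most $1/2e$ when $T$ is a large multiple of $n^5$. ∎

## 4. Droplets

Fix $\delta=10^{-6}$. For an integer $\ell$ and a slope $s\in\delta\mathbb Z\cap[-1,1]$, call $y-sx$ the *height* of the point $(x,y)$. Define the *window* and its *floor* by
$$W=\{(x,y)\in\mathbb Z^2:|x|\le\ell,\ 0<y-sx\le\ell\},\qquad F=\{(x,y)\in\mathbb Z^2:|x|\le\ell,\ y\le sx\}.$$
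A *spike* is a minus path in $W$ from a site adjacent to $F$ to a site of height at least $\delta\ell$. Let $\pi_W$ be the Ising measure on $W$ with minus on $F$ and plus at all other outside sites. This boundary condition is ordered.

### 4.1. Spikes in equilibrium

**Lemma 5.** *Let $\beta>\beta_c$. For either direction of the diagonals, $\pi_W(\text{there is a spike})\le Ce^{-c\ell}$.*

*Proof.* The boundary condition changes sign at two dual vertices $a$ and $b$, within bounded distance of $(-\ell,-s\ell)$ and $(\ell,s\ell)$. These are joined by an open contour $\lambda$.

Let $\langle\cdot\rangle^*$ be the free Ising measure on the dual graph of $W$ at the dual inverse temperature. Let $\tau$ be the surface tension. It is a norm, and it equals the exponential decay rate of the infinite-volume dual two-point function. We use three standard facts from the random-line representation ([22]; see also [16, Section 2]). For some $\kappa=\kappa(\beta)>0$,
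$$\pi_W(z\in\lambda)\le\frac{\langle\sigma_a\sigma_z\rangle^*\langle\sigma_z\sigma_b\rangle^*}{\langle\sigma_a\sigma_b\rangle^*},\qquad \langle\sigma_x\sigma_y\rangle^*\le e^{-\tau(x-y)},$$
$$\tau(x)+\tau(y)-\tau(x+y)\ge\kappa\bigl(|x|+|y|-|x+y|\bigr).$$

We next bound the denominator. Let $\eta>0$. Choose a lattice vector $g$ of slope $s$, and then a radius $r$, so that the dual correlation between $0$ and $g$ in the free box of radius $r$ is at least $e^{-\tau(g)-\eta|g|}$.

Join $a$ to $b$ by a chain of translates of $g$ at height $3r+3$, completed by a bounded number of single edges at each end. By Griffiths' inequalities, $\langle\sigma_a\sigma_b\rangle^*$ is at least the product of the correlations along the chain. For large $\ell$ this gives
$$\langle\sigma_a\sigma_b\rangle^*\ge c_\eta\, e^{-\tau(b-a)-3\eta\ell}.$$

A spike forces $\lambda$ to visit a vertex $z$ of height at least $\delta\ell-2$. Any such $z$ satisfies $|z-a|+|b-z|-|b-a|\ge c\ell$. Take $\eta$ small and sum over the $O(\ell^2)$ choices of $z$. There are finitely many slopes, so the constants are uniform in $s$. ∎

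### 4.2. Large droplets contain spikes

We place windows on the torus with any origin, any of the eight lattice orientations, and any scale $K/10^5\le\ell\le L/100$. There are $O(L^3)$ such windows, and each embeds in $\mathbb T$ together with its adjacent sites. Let $\mathcal C_W$ be the event that there is a spike contained in $\mathcal D_{W,F}(\sigma)$.

**Lemma 6.** *If $\sigma\in\mathcal L$, then $\sigma$ or $-\sigma$ belongs to $\mathcal C_W$ for one of these windows.*

*Proof.* Lift a contractible contour of diameter at least $K$ to a Jordan curve $\gamma$ in the plane, with interior $G$.

*Step 1: an arc whose ends are close.* We find an arc $\alpha\subseteq\gamma$ with an endpoint $o$ such that the Euclidean radius $R=\max_{z\in\alpha}|z-o|$ lies in $[K/2,71L]$, and the other endpoint is within $R/5$ of $o$. If $\gamma$ has diameter at most $50L$, take the whole curve, started and ended at any point $o$.

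Suppose the diameter is larger. Distinct lifts of the contour are disjoint and enclose equal areas, so $G$ is disjoint from its translates by nonzero vectors of $L\mathbb Z^2$. A *crosscut* is a component of the intersection of $G$ with a horizontal or vertical lattice line. By the previous remark, every crosscut has length at most $L$.

Consider the arcs of $\gamma$ that have diameter at least $10L$ and whose ends are joined by a crosscut. There is such an arc, since one of the two arcs cut off by any crosscut qualifies. Let $\alpha$ be minimal under inclusion, with crosscut $I$ and endpoint $o$. It suffices to show that $\alpha$ has diameter at most $50L$.

If not, some $z\in\alpha$ differs from $o$ by more than $25L$ in one coordinate. Take a lattice line separating $z$ from $o$ in that coordinate, at distance between $12L$ and $13L$ from $o$. It separates $z$ from all of $I$. The crosscuts on this line divide $G$ into pieces whose adjacency graph is a tree, so a single one of them separates $z$ from $I$. That crosscut cuts off a proper subarc of $\alpha$ which contains $z$ and has diameter at least $12L$. This contradicts minimality.

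*Step 2: a bulge.* Let $z\in\alpha$ satisfy $|z-o|=R$, and put $\ell=\lfloor R/10^4\rfloor$. Orient the axes so that $z-o$ is within $45^\circ$ of the upward direction. The circle of radius $R$ about $o$ then has slope $s_0\in[-1,1]$ at $z$. Choose an allowed slope $s$ within $\delta$ of $s_0$. Put the origin of the window at a lattice point nearest to $z-(0,2\delta\ell)$, so that $z$ has height within $1$ of $2\delta\ell$.

Write $u=x-z_1$. The disc lies below the parabola $y=z_2+s_0u-u^2/2R$. So every point of the disc with nonnegative height satisfies
$$u^2/2R\le2\delta\ell+1+\delta|u|.$$
Since $R\le2\cdot10^4\ell$ and $\ell$ is large, this forces $|u|<\ell/2$. The height of such a point is also less than $\ell/2$.

The ends of $\alpha$ are at distance at least $4R/5$ from $z$, so they have negative height. Follow $\alpha$ from $z$ in both directions until the height first vanishes. The resulting subarc $\alpha'$, together with a segment of the line $y=sx$, bounds a region. The set $S$ of sites inside this region is contained in $W$.

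*Step 3: the spike.* After replacing $\sigma$ by $-\sigma$ if necessary, the flank of $\alpha'$ facing away from the region is plus. A site of $\partial S\setminus F$ is joined to $S$ by an edge crossing $\alpha'$, so it is plus. Thus $S$ is admissible, and $S\subseteq\mathcal D_{W,F}(\sigma)$.

The other flank of $\alpha'$ is minus. Follow it from $z$ until it first becomes adjacent to $F$. This path lies in $S$ and starts at height at least $2\delta\ell-3\ge\delta\ell$, so it is a spike. ∎

### 4.3. Proof of Lemma 2

Fix a window, and let $\mathcal D=\mathcal D_{W,F}$ and $T=L^{13}$. Let $X$ be the censored dynamics started from any configuration. Let $Z$ be the sampler for $\pi_W$ started from all minus.

At each site of $\partial\mathcal D$, either $X$ is frozen at plus, or the site is in $F$ and $Z$ is minus. So $X\ge Z$ on $\mathcal D$ at all times. Consequently, if $X_T\in\mathcal C_W$ then $Z_T$ has a spike.

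By Lemma 4 with $n\le L^2$, the law of $Z_T$ is within $\varepsilon_L$ of $\pi_W$. By Lemma 5 and $\ell\ge K/10^5$, it has a spike with probability at most $\varepsilon_L$. Lemma 1 now gives
$$\nu(\mathcal C_W)\le\nu P_T^{\mathcal D}(\mathcal C_W)+T\Phi(\nu)\le\varepsilon_L+L^{13}\Phi(\nu).$$
The same bound holds with the signs exchanged. Sum over the $O(L^3)$ windows and apply Lemma 6. ∎

## 5. Stripes

We work on a cylinder $\mathbb Z^2/w\mathbb Z$ with $L\le w_1\le L^2$ and $|w_2|\le w_1$. The height $h(x,y)=y-w_2x/w_1$ is well defined on it. Heights of adjacent sites differ by at most $2$.

### 5.1. The interface touches a rough wall

Let $S$ contain exactly one site of each column, with $-2L^2-1\le h<0$ on $S$. For $k\ge0$ put $S_k=S-(0,k)$. Let $\mu_k$ be the Ising measure with plus spins on $U=\{h\ge0\}$ and minus spins on $S_k$ and all sites below it. These boundary conditions are ordered. Let $\mathcal P$ be the plus cluster of $U$.

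**Lemma 7.** *Let $\beta>\beta_c$. There is $k$ with $1\le k\le8L^2$ such that*
$$\mu_k(\mathcal P\cap S_{k-1}\ne\emptyset)\ge\frac1{24L^2}.$$

*Proof.* Write $p_k$ for the probability on the left.

*Step 1: moving the wall.* We show that the laws of $\mathcal P$ under $\mu_k$ and $\mu_{k-1}$ are within $p_k$ in total variation.

Sample $\sigma\sim\mu_k$ and $\sigma'\sim\mu_{k-1}$ one site at a time, keeping $\sigma'\le\sigma$. First reveal $S_{k-1}$. Then reveal every free site adjacent to a revealed site at which $\sigma$ is plus, and continue until no such site remains.

Every revealed site that is plus in $\sigma$ is joined to $S_{k-1}$ by a plus path. If none of these sites is adjacent to $U$, then the unrevealed free sites have the same boundary condition in both configurations, and we fill them in identically. In that case $\mathcal P(\sigma)$ contains no revealed site, and $\mathcal P(\sigma')=\mathcal P(\sigma)$. Otherwise $\mathcal P(\sigma)$ meets $S_{k-1}$, which has probability $p_k$.

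*Step 2: a flat cylinder.* Put $d=4L^2$. Let $\bar\mu$ be the Ising measure with plus spins on $U$ and minus spins on $\{h\le-2d\}$, and let $\mathcal Q$ be the minus cluster of the latter set. Define
$$A^+=\{\mathcal P\text{ meets }\{h\le-d+3\}\},\qquad A^-=\{\mathcal Q\text{ meets }\{h\ge-d-3\}\}.$$
A half-turn combined with the spin flip preserves $\bar\mu$ and the triangulation, and exchanges these events. So $\bar\mu(A^+)=\bar\mu(A^-)$.

If $A^+$ fails, there is a minus circuit winding around the cylinder in $\{h>-d+1\}$. If $A^-$ fails, then $\mathcal Q$ and its adjacent sites lie in $\{h<-d-1\}$. Condition on such a $\mathcal Q$. The remaining free sites carry an Ising measure with plus boundary condition.

Couple this measure with the wired random-cluster measure with $q=2$ and $p=1-e^{-2\beta}$. A winding minus circuit has no open connection to the boundary, and it separates the two ends of the cylinder. Its presence therefore implies a winding dual circuit that crosses only closed edges.

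We now use [6, Theorem 1.2], applied to the dual model. For $\beta>\beta_c$, in a box of radius $r$ with any boundary condition, a dual path of this kind joins the centre to the boundary with probability at most $Ce^{-cr}$. Boxes of radius $\lfloor L/3\rfloor$ embed in the cylinder. A union bound shows that a winding minus circuit has conditional probability at most $CL^4e^{-cL}$.

Thus $\bar\mu(A^+\cup A^-)\ge1-\varepsilon_L$, and so $\bar\mu(A^+)\ge1/3$.

*Step 3: conclusion.* The event $A^+$ is increasing and depends only on $\mathcal P$. It is impossible under $\mu_0$. The measure $\mu_{2d}$ dominates $\bar\mu$, so $\mu_{2d}(A^+)\ge1/3$. By Step 1, $\sum_{k=1}^{2d}p_k\ge1/3$, and the lemma follows. ∎

### 5.2. Proof of Lemma 3

For an edge $e$ of the triangulation, let $\mathcal N_e$ be the event that $e$ is crossed by a non-contractible contour $\gamma$. On $\mathcal N_e$, let $\mathcal D(\sigma)$ be the complement of the two flanks of $\gamma$. Off $\mathcal N_e$, let $\mathcal D(\sigma)=\emptyset$. The spins on the flanks determine $\gamma$, so this is a censoring rule. Define
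$$\mathcal K=\{\sigma:\sigma^u\in\mathcal L\text{ for some }u\in\mathbb T\}.$$
We will show that, with $T=L^{25}$,
$$P_T^{\mathcal D}(\sigma,\mathcal K)\ge\frac1{25L^2}\qquad\text{for every }\sigma\in\mathcal N_e.\tag{12}$$

*Cutting the torus.* Let $w\in L\mathbb Z^2$ be the period of a lift of $\gamma$ to the plane. Exchanging the axes if needed, assume $|w_2|\le w_1$. The cylinder $\mathbb Z^2/w\mathbb Z$ covers the torus. Two consecutive lifts of $\gamma$ bound an annulus $\mathcal A$ in it, whose sites correspond bijectively to those of $\mathbb T$.

The two flanks of $\gamma$ run along the two boundary curves of $\mathcal A$. After a half-turn if needed, the plus flank $\Gamma^+$ runs along the upper curve and the minus flank $\Gamma^-$ along the lower one. Each flank contains a winding circuit.

The $L^2$ sites of $\mathcal A$ form a connected set. Hence $L\le w_1\le L^2$, and $h$ varies by at most $2L^2$ on $\mathcal A$. Translate $\mathcal A$ vertically so that its heights lie in $[-2L^2-1,0)$.

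Let $S$ consist of the highest site of $\Gamma^-$ in each column. Take $k$ from Lemma 7, and translate $\mathcal A$ down by a further $k$ units. Then $S_k\subseteq\Gamma^-$, all of $\Gamma^-$ is fixed at minus under $\mu_k$, and $\mathcal A$ is disjoint from $U$.

*Comparison.* Let $X$ be the censored dynamics started from $\sigma$, viewed on $\mathcal A$. Let $Z$ be the sampler for $\mu_k$ started from all minus.

We have $\partial\mathcal D\subseteq\Gamma^+\cup\Gamma^-$. The chain $X$ is plus on $\Gamma^+$, and $Z$ is minus on $\Gamma^-$. So $X\ge Z$ on $\mathcal A$ at all times.

The measure $\mu_k$ has at most $11L^4$ free sites. By Lemma 4, the law of $Z_T$ is within $\varepsilon_L$ of $\mu_k$. By Lemma 7, with probability at least $1/25L^2$ the configuration $Z_T$ has a plus path from $U$ to the site $z$ directly above some $u\in S_k\subseteq\Gamma^-$.

The site $z$ lies in $\mathcal A$. Indeed, if the edge $uz$ crossed the upper curve, then $u$ would belong to $\Gamma^+$. The path cannot cross the lower curve, because it avoids $\Gamma^-$. After its last crossing of the upper curve it is therefore a path in $\mathcal A$ from $\Gamma^+$ to $z$. This part is plus in $X_T$ as well.

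*Cutting the stripe.* Now flip $u$ to plus in $X_T$. On the torus, $u$ is adjacent to a site of $\Gamma^+$ across $\gamma$. So the new configuration has a closed plus path that crosses the curve $\gamma$ exactly once. It also has a plus circuit in $\Gamma^+$ homotopic to $\gamma$.

Every non-contractible curve meets one of these two loops, whereas a contour meets neither. Hence all contours of the new configuration are contractible, and its outer cluster is plus.

On the other hand, $\Gamma^-\setminus\{u\}$ still contains a minus path of diameter at least $L-3$. This path is enclosed by a contour of at least that diameter. So $X_T\in\mathcal K$, which proves (12).

*Conclusion.* By (2) and Lemma 2,
$$\nu(\mathcal K)\le CL^2\nu(\mathcal L)+C\Phi(\nu)\le CL^{18}\Phi(\nu)+\varepsilon_L.$$
By (12) and Lemma 1,
$$\frac{\nu(\mathcal N_e)}{25L^2}\le\nu P^{\mathcal D}_T(\mathcal K)\le\nu(\mathcal K)+L^{25}\Phi(\nu).$$
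Thus $\nu(\mathcal N_e)\le CL^{27}\Phi(\nu)+\varepsilon_L$. Summing over the $3L^2$ edges proves the lemma. ∎

## 6. Conclusion

The argument of [19] bounds the true dynamics by censored dynamics that need not converge to equilibrium. Lemma 1 makes such bounds available from any initial state, and allows the censored region to depend on the configuration. That lemma holds for Gibbs samplers on any graph. The remaining steps use monotonicity, planar topology and the square-lattice identity of Section 3.1.

### 6.1. Open problems

An interface of length $L$ should diffuse with a coefficient of order $1/L$. The two sides of a macroscopic stripe should then meet after a time of order $L^3$.

**Conjecture 1.** *For every $\beta>\beta_c$, the Gibbs sampler on the $L\times L$ torus, taken modulo the global spin flip, has mixing time of order $L^3$.*

Our proof does not cover the box with free boundary conditions, because a free side cannot be compared monotonically with a longer cylinder. It would also be interesting to obtain a polynomial rate of coarsening on $\mathbb Z^2$ from independent uniform spins.

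## References

[1] M. Aizenman. Translation invariance and instability of phase coexistence in the two-dimensional Ising system. *Comm. Math. Phys.* 73 (1980).

[2] A. Blanca, R. Gheissari, H. Park and X. Zhang. Rapid mixing of Potts Glauber dynamics throughout uniqueness. arXiv:2610.42059.

[3] A. J. Bray. Theory of phase-ordering kinetics. *Adv. Phys.* 43 (1994).

[4] L. Coquille and Y. Velenik. A finite-volume version of Aizenman–Higuchi theorem for the 2d Ising model. *Probab. Theory Related Fields* 153 (2012).

[5] J. Ding, E. Lubetzky and Y. Peres. Censored Glauber dynamics for the mean field Ising model. *J. Stat. Phys.* 137 (2009).

[6] H. Duminil-Copin, A. Raoufi and V. Tassion. Sharp phase transition for random-cluster and Potts models via decision trees. *Ann. of Math.* 189 (2019).

[7] S. Ganguly and R. Gheissari. Polynomial mixing for 2D Ising with plus boundary conditions. arXiv:2611.31180.

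[8] R. Gheissari and A. Sinclair. Low-temperature Ising dynamics with random initializations. *Ann. Appl. Probab.* 33 (2023).

[9] R. Gheissari and A. Sly. Rapid phase ordering of Ising dynamics on $\mathbb Z^2$. arXiv:2605.08052.

[10] R. Gheissari, A. Sly and Y. Sohn. Rapid phase ordering for Ising and Potts dynamics on random regular graphs. Preprint (2025).

[11] Y. Higuchi. On the absence of non-translation invariant Gibbs states for the two-dimensional Ising model. In *Random Fields (Esztergom, 1979)*, North-Holland (1981).

[12] R. Holley. Free energy in a Markovian model of a lattice spin system. *Comm. Math. Phys.* 23 (1971).

[13] H. R. Künsch. Non reversible stationary measures for infinite interacting particle systems. *Z. Wahrsch. Verw. Gebiete* 66 (1984).

[14] D. A. Levin, M. J. Luczak and Y. Peres. Glauber dynamics for the mean-field Ising model: cut-off, critical power law, and metastability. *Probab. Theory Related Fields* 146 (2010).

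[15] K. Liu, S. Mohanty, P. Raghavendra, A. Rajaraman and D. X. Wu. Locally stationary distributions: a framework for analyzing slow-mixing Markov chains. *FOCS* (2024).

[16] E. Lubetzky, F. Martinelli, A. Sly and F. L. Toninelli. Quasi-polynomial mixing of the 2D stochastic Ising model with "plus" boundary up to criticality. *J. Eur. Math. Soc.* 15 (2013).

[17] E. Marcelli and F. Martinelli. Some new results on the two-dimensional kinetic Ising model in the phase coexistence region. *J. Stat. Phys.* 84 (1996).

[18] F. Martinelli. Lectures on Glauber dynamics for discrete spin models. *Lecture Notes in Math.* 1717 (1999).

[19] E. Mossel and A. Sly. Exact thresholds for Ising–Gibbs samplers on general graphs. *Ann. Probab.* 41 (2013).

[20] V. Paliy and Y. Sohn. Rapid mixing within a phase for Ising models. arXiv:2610.23777.

[21] Y. Peres and P. Winkler. Can extra updates delay mixing? *Comm. Math. Phys.* 323 (2013).

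[22] C.-E. Pfister and Y. Velenik. Interface, surface tension and reentrant pinning transition in the 2D Ising model. *Comm. Math. Phys.* 204 (1999).
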